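\documentclass[12pt]{amsart}

\usepackage{amsmath, amssymb}
\usepackage{hyperref}
\usepackage{mathptmx}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\numberwithin{equation}{section}

\newcommand{\Ric}{\operatorname{Ric}}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\re}{Re}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\gfs}{g_{\mathrm{FS}}}
\newcommand{\ii}{\sqrt{-1}\,}

\title[The volume sphere theorem for definite four-manifolds]
{The optimal volume sphere theorem for definite four-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the best constant in Perelman's volume sphere theorem for
four-manifolds with definite intersection form. If such a manifold is
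closed, has $b_2\ge1$ and carries a metric with $\Ric\ge3$, then its
volume is at most $3/4$ of the volume of the unit sphere, and only the
Fubini--Study metric attains this value. If $b_2\ge2$, the ratio is
less than $2/3$. This applies to all connected sums of two or more
copies of $\CP^2$. The proof uses an elliptic operator on one-forms
with values in a line bundle, whose Bochner formula does not involve
the Weyl tensor and whose index does not involve $b^+$.
\end{abstract}

\maketitle

\section{Introduction}

Let $(M,g)$ be a closed connected Riemannian four-manifold with
\begin{equation}\label{eq:ricci}
 \Ric_g\ge3g.
\end{equation}
We denote by $\omega_n$ the volume of the unit sphere $\mathbb S^n$, so
that $\omega_4=8\pi^2/3$. The theorems of Myers and Bishop, applied to
the universal cover, give
\begin{equation}\label{eq:bishop}
 \Vol_g(M)\le\frac{\omega_4}{|\pi_1(M)|}.
\end{equation}
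When $M$ is oriented, $b^+$ and $b^-$ are the numbers of positive and
negative eigenvalues of its intersection form, and $b_2=b^++b^-$. We
call $M$ \emph{definite} if it is oriented and one of $b^+$, $b^-$ is
zero. The basic examples are $\mathbb S^4$ and the connected sums
$k\CP^2$ of $k$ equally oriented complex projective planes.

Perelman \cite{P94} proved that there is a constant $\theta_n<1$ such
that every closed $n$-manifold with $\Ric\ge n-1$ and volume greater
than $\theta_n\omega_n$ is homeomorphic to $\mathbb S^n$. Cheeger and
Colding \cite{CC97} later obtained a diffeomorphism. The least
admissible constant in dimension three is $1/2$, by Bishop's inequality
and Hamilton's theorem \cite{H82}. To our knowledge it has not been
found for any $n\ge4$. In dimension four, let $\gfs$ be the
Fubini--Study metric and $g_\times$ the product of two round metrics,
both scaled to have Einstein constant $3$. Then
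\[
 \Vol_{\gfs}(\CP^2)=2\pi^2=\frac34\,\omega_4,
 \qquad
 \Vol_{g_\times}(\mathbb S^2\times\mathbb S^2)
 =\frac{16\pi^2}{9}=\frac23\,\omega_4.
\]
Hence $\theta_4\ge3/4$, and the question is whether $3/4$ is
admissible.

One difficulty is that large Betti numbers do not force the volume to
be small. Perelman \cite{P97} constructed metrics satisfying
\eqref{eq:ricci} on $k\CP^2$, for arbitrarily large $k$, with volumes
bounded below independently of $k$. In the other direction, Gursky and
LeBrun \cite{GL98} used $\mathrm{spin}^c$ Dirac operators to bound the
Yamabe constants of $k\CP^2$ by $4\pi\sqrt{2k+16}$. By a theorem of
Ilias \cite{I83}, a metric satisfying \eqref{eq:ricci} has Yamabe
constant at least $12\Vol_g(M)^{1/2}$. Together these results yield
\begin{equation}\label{eq:GL}
 \Vol_g(k\CP^2)\le\frac{k+8}{12}\,\omega_4.
\end{equation}
This is sharp for $k=1$; see also \cite{Pe09}. It gives the ratios
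$5/6$ and $11/12$ for $k=2$ and $k=3$, and for $k\ge4$ it does not
improve on \eqref{eq:bishop}.

We prove a bound that does not deteriorate with $k$, and which answers
the question for all definite manifolds.

\begin{theorem}\label{thm:main}
Let $(M,g)$ be a closed connected definite Riemannian four-manifold
with $\Ric_g\ge3g$. If $b_2(M)\ge2$, then
\begin{equation}\label{eq:main-two}
 \Vol_g(M)<\frac23\,\omega_4.
\end{equation}
If $b_2(M)\ge1$, then
\begin{equation}\label{eq:main-one}
 \Vol_g(M)\le\frac34\,\omega_4,
\end{equation}
with equality exactly when $(M,g)$ is isometric to $(\CP^2,\gfs)$.
\end{theorem}

The growth in \eqref{eq:GL} has a topological cause. The determinant
line bundle of a $\mathrm{spin}^c$ structure has odd degree on every
summand of $k\CP^2$, so the square of its Chern class is at least $k$.
We replace the Dirac operator by
\begin{equation}\label{eq:operator}
 \mathcal D_A=d_A^*\oplus\sqrt2\,d_A^-:
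 \Omega^1(L)\longrightarrow\Omega^0(L)\oplus\Omega^-(L),
\end{equation}
where $L$ is any Hermitian line bundle with a unitary connection $A$,
and $\Omega^-$ denotes anti-self-dual two-forms. With an adjoint bundle
in place of $L$, this is the deformation operator of Atiyah, Hitchin
and Singer \cite{AHS78}. If $b_1=b^-=0$, its index is $c_1(L)^2-1$,
whatever the value of $b^+$. A class of square $2$ therefore suffices
to produce a solution, and Donaldson's theorem \cite{D83} supplies such
a class. The Bochner formula for $\mathcal D_A$ contains the Ricci
tensor instead of the scalar curvature, which suits the hypothesis
\eqref{eq:ricci}.

To pass from a solution to a volume bound, we combine a refined Kato
inequality with a sharp Sobolev inequality. This step follows the
method of Gursky and LeBrun \cite{GL98}. The case $b_2=1$ of
Theorem~\ref{thm:main} is likewise a consequence of their work and
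that of Ilias, and we include its proof for completeness. The new
assertion is \eqref{eq:main-two}.

Freedman's classification \cite{F82} turns the volume bounds into a
sphere theorem.

\begin{corollary}\label{cor:sphere}
Let $(M,g)$ be a closed connected definite Riemannian four-manifold
with $\Ric_g\ge3g$.
\begin{enumerate}
\item If $\Vol_g(M)\ge\frac23\omega_4$, then $M$ is homeomorphic to
$\mathbb S^4$ or to $\CP^2$.
\item If $\Vol_g(M)\ge\frac34\omega_4$, then either $M$ is
homeomorphic to $\mathbb S^4$, or $(M,g)$ is isometric to
$(\CP^2,\gfs)$.
\end{enumerate}
\end{corollary}

Our argument does not treat indefinite intersection forms. Thus we do
not prove that $3/4$ is admissible for all four-manifolds; any
counterexample must have $b^+>0$ and $b^->0$. We also do not know
whether the constant in \eqref{eq:main-two} is optimal.

\section{Proof of the main theorem}

Forms are normed so that $|e^1\wedge e^2|=1$ for an orthonormal
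coframe $e^1,\dots,e^4$. On functions and on sections of bundles,
$\Delta=\sum_i\nabla^2_{e_i,e_i}=-\nabla^*\nabla$. The scalar
curvature is denoted by $R_g$.

We begin with the algebraic fact behind the refined Kato inequality
for operators of Dirac type. It is well known; see \cite{CGH00,GL98}.

\begin{lemma}\label{lem:kato}
Let $E$ and $E'$ be Hermitian vector spaces, and let
$\gamma:\mathbb R^4\to\operatorname{Hom}(E,E')$ be a real linear map
such that
\begin{equation}\label{eq:symbol}
 |\gamma(\xi)z|=|\xi|\,|z|
 \qquad\text{for all }\xi\in\mathbb R^4,\ z\in E.
\end{equation}
If a real linear map $T:\mathbb R^4\to E$ satisfies
$\sum_i\gamma(e_i)T(e_i)=0$, then
\[
 |T(\xi)|^2\le\frac34\sum_{i=1}^4|T(e_i)|^2
\]
for every unit vector $\xi$.
\end{lemma}

\begin{proof}
Both sums are independent of the orthonormal basis, so we may assume
$e_1=\xi$. By \eqref{eq:symbol},
\[
 |T(e_1)|^2
 =\Bigl|\sum_{i=2}^4\gamma(e_i)T(e_i)\Bigr|^2
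 \le3\sum_{i=2}^4|T(e_i)|^2.
\]
Now add $3|T(e_1)|^2$ to both sides.
\end{proof}

We shall use two known results on closed connected four-manifolds
satisfying \eqref{eq:ricci}. The first is the Sobolev inequality of
Ilias \cite{I83}:
\begin{equation}\label{eq:sobolev}
 2\Vol_g(M)^{1/2}\,\|u\|_{L^4}^2
 \le\int_M\bigl(|\nabla u|^2+2u^2\bigr)\,dv_g,
 \qquad u\in W^{1,2}(M).
\end{equation}
The second is a theorem of Bidaut-V\'eron and V\'eron
\cite[Theorem~6.1]{BV91}: unless $(M,g)$ is conformally diffeomorphic
to the round sphere, every smooth positive solution of
\begin{equation}\label{eq:BV}
 -\Delta u+2u=u^3
\end{equation}
is constant.

\begin{lemma}\label{lem:volume}
Let $(M,g)$ be a closed connected four-manifold with $\Ric_g\ge3g$.
Let $E$ and $E'$ be Hermitian vector bundles over $M$, let $\nabla$ be
a unitary connection on $E$, and let
$\gamma:T^*M\to\operatorname{Hom}(E,E')$ be a bundle map satisfying
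\eqref{eq:symbol} in each fiber. Suppose that a smooth section
$\psi\not\equiv0$ of $E$ and a continuous function $w\ge0$ satisfy
\begin{equation}\label{eq:hypotheses}
 \sum_i\gamma(e^i)\nabla_{e_i}\psi=0,
 \qquad
 \re\langle\Delta\psi,\psi\rangle\ge(3-w)|\psi|^2.
\end{equation}
Then
\begin{equation}\label{eq:volume-w}
 9\Vol_g(M)\le\int_Mw^2\,dv_g.
\end{equation}
If equality holds and $b_2(M)>0$, then $w\equiv3$ and $\psi$ is
parallel.
\end{lemma}

\begin{proof}
Put $h=|\psi|^2$. Since
$\nabla_\xi h=2\re\langle\nabla_\xi\psi,\psi\rangle$,
Lemma~\ref{lem:kato} and \eqref{eq:hypotheses} give
\begin{equation}\label{eq:h}
 |\nabla h|^2\le3h\,|\nabla\psi|^2,
 \qquad
 \Delta h\ge2|\nabla\psi|^2+2(3-w)h.
\end{equation}
For $\varepsilon>0$, the smooth function
$u_\varepsilon=(h+\varepsilon)^{1/3}$ therefore satisfies
\begin{align*}
 u_\varepsilon\Delta u_\varepsilon
 &=\frac13(h+\varepsilon)^{-1/3}
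 \left(\Delta h-\frac23\,\frac{|\nabla h|^2}{h+\varepsilon}\right)\\
 &\ge\frac23(3-w)\,h\,(h+\varepsilon)^{-1/3}.
\end{align*}
Integrating by parts, we find
\begin{equation}\label{eq:regularized}
 \int_M|\nabla u_\varepsilon|^2\,dv_g
 \le\frac23\int_M(w-3)\,h\,(h+\varepsilon)^{-1/3}\,dv_g.
\end{equation}

Let $u=h^{1/3}$. As $\varepsilon\to0$, the functions $u_\varepsilon$
converge uniformly to $u$. The functions $h(h+\varepsilon)^{-1/3}$ lie
between $0$ and $u^2$ and converge pointwise to $u^2$. By
\eqref{eq:regularized}, the family $u_\varepsilon$,
$0<\varepsilon\le1$, is bounded in $W^{1,2}(M)$. Hence
$u\in W^{1,2}(M)$, and weak lower semicontinuity gives
\[
 \int_M|\nabla u|^2\,dv_g\le\frac23\int_M(w-3)u^2\,dv_g.
\]
Together with \eqref{eq:sobolev} and the Cauchy--Schwarz inequality,
this yields
\begin{equation}\label{eq:chain}
\begin{split}
 2\Vol_g(M)^{1/2}\|u\|_{L^4}^2
 &\le\int_M\bigl(|\nabla u|^2+2u^2\bigr)\,dv_g\\
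 &\le\frac23\int_Mwu^2\,dv_g
 \le\frac23\,\|w\|_{L^2}\|u\|_{L^4}^2.
\end{split}
\end{equation}
As $u\not\equiv0$, inequality \eqref{eq:volume-w} follows.

Assume that equality holds in \eqref{eq:volume-w} and that $b_2(M)>0$.
Then all three inequalities in \eqref{eq:chain} are equalities. In
particular $u$ is extremal for \eqref{eq:sobolev}, so it is a weak
solution of
\[
 -\Delta u+2u=\kappa u^3
\]
for some constant $\kappa>0$. Being continuous, $u$ is smooth by
elliptic regularity, and it is positive by the strong maximum
principle. The function $\sqrt\kappa\,u$ solves \eqref{eq:BV}, and $M$
is not diffeomorphic to $\mathbb S^4$. Hence $u$ is constant. Equality
in the last step of \eqref{eq:chain} shows that $w$ is constant, and
equality in \eqref{eq:volume-w} gives $w\equiv3$. Since $h$ is
constant, the second inequality in \eqref{eq:h} now forces
$\nabla\psi=0$.
\end{proof}

We next apply Lemma~\ref{lem:volume} to the operator
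\eqref{eq:operator}. Suppose that $M$ is oriented, and let
$c\in H^2(M;\mathbb Z)$. Write $\varphi=\varphi^++\varphi^-$ for the
harmonic two-form representing $2\pi c$, split into its self-dual and
anti-self-dual parts, and set
\[
 c_+^2=\frac1{4\pi^2}\int_M|\varphi^+|^2\,dv_g.
\]
If $b^-=0$, then $\varphi^-=0$ and $c_+^2$ equals the
self-intersection number $c^2$. There is a Hermitian line bundle $L$
with $c_1(L)=c$, and it has a unitary connection $A$ with curvature
\begin{equation}\label{eq:connection}
 F=-\ii\varphi.
\end{equation}
Indeed, the curvature of any unitary connection on $L$ differs from
the right-hand side by the differential of an imaginary one-form,
which can be subtracted from the connection.

\begin{proposition}\label{pro:forms}
Let $(M,g)$ be a closed connected oriented four-manifold with
$\Ric_g\ge3g$, and let $c\in H^2(M;\mathbb Z)$ satisfy $c^2>1+b^-$.
Then
\begin{equation}\label{eq:forms}
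 \Vol_g(M)\le\frac{8\pi^2}{9}\,c_+^2=\frac{c_+^2}{3}\,\omega_4.
\end{equation}
The inequality is strict unless the universal cover of $(M,g)$ is a
Riemannian product of two surfaces diffeomorphic to $\mathbb S^2$.
\end{proposition}

\begin{proof}
Choose $L$ and $A$ as in \eqref{eq:connection}, and equip
$E=T^*M\otimes L$ with the tensor product connection. Then
$\mathcal D_A=\sum_i\gamma(e^i)\nabla_{e_i}$, where
\[
 \gamma(\xi)z=\bigl(-\iota_\xi z,\ \sqrt2\,(\xi\wedge z)^-\bigr).
\]
The self-dual and anti-self-dual parts of a real decomposable two-form
have equal length. Applying this to the real and imaginary parts of
$\xi\wedge z$ in a unitary frame of $L$, we get
\[
 |\gamma(\xi)z|^2=|\iota_\xi z|^2+|\xi\wedge z|^2=|\xi|^2|z|^2.
\]
Thus \eqref{eq:symbol} holds. Since both bundles in
\eqref{eq:operator} have complex rank four, $\mathcal D_A$ is
elliptic.

Its index is computed as in \cite[Section~6]{AHS78}. In terms of the
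locally defined spinor bundles $S^\pm$, its symbol is that of the
twisted Dirac operator from $S^+\otimes S^-\otimes L$ to
$S^-\otimes S^-\otimes L$. The Atiyah--Singer theorem gives
\[
 \ind_{\mathbb C}\mathcal D_A
 =\int_M\widehat A(M)\,\ch(S^-)\,e^{c}.
\]
Here $\widehat A(M)\ch(S^-)$ is a rational characteristic class of
$TM$, defined whether or not $M$ is spin. It has constant term $2$ and
no term of degree two. The index is therefore $c^2$ plus the index of
the untwisted operator, which is $b_1-1-b^-$ by Hodge theory. As
$\pi_1(M)$ is finite, we obtain
\begin{equation}\label{eq:index}
 \ind_{\mathbb C}\mathcal D_A=c^2-1-b^->0.
\end{equation}
Hence there is a smooth $\alpha\in\Omega^1(L)$, not identically zero,
with
\[
 d_A^*\alpha=0,\qquad d_A^-\alpha=0.
\]

We derive the Bochner formula for $\alpha$ in an oriented orthonormal
frame, summing over repeated indices. Let
$\beta_{ij}=\nabla_i\alpha_j-\nabla_j\alpha_i$ be the components of
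$d_A\alpha$. Since $\nabla_i\alpha_i=0$, commuting derivatives gives
\begin{equation}\label{eq:commute}
 \Delta\alpha_j
 =\nabla_i\beta_{ij}+\nabla_i\nabla_j\alpha_i
 =\nabla_i\beta_{ij}+\Ric_{ij}\alpha_i+F_{ij}\alpha_i.
\end{equation}
Self-duality of $\beta$ means that
$\beta_{ij}=\epsilon_{ijkl}\nabla_k\alpha_l$, where $\epsilon$ is the
volume form. Consequently
\begin{align*}
 \nabla_i\beta_{ij}
 &=\frac12\,\epsilon_{ijkl}
 (\nabla_i\nabla_k-\nabla_k\nabla_i)\alpha_l\\
 &=\frac12\,\epsilon_{ijkl}F_{ik}\alpha_l
 =(*F)_{lj}\alpha_l,
\end{align*}
because the term containing the Riemann tensor vanishes by the first
Bianchi identity. Substituting into \eqref{eq:commute} and using
$F+*F=2F^+$, we arrive at
\begin{equation}\label{eq:bochner}
 \Delta\alpha_j=\Ric_{ij}\alpha_i+2F^+_{ij}\alpha_i.
\end{equation}

At any given point, the oriented coframe can be chosen so that
\begin{equation}\label{eq:normal-form}
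 \varphi^+=\frac{|\varphi^+|}{\sqrt2}
 \bigl(e^1\wedge e^2+e^3\wedge e^4\bigr).
\end{equation}
The matrix $(F^+_{ij})$ thus has operator norm $|\varphi^+|/\sqrt2$,
and \eqref{eq:bochner} implies
\[
 \re\langle\Delta\alpha,\alpha\rangle
 \ge\bigl(3-\sqrt2\,|\varphi^+|\bigr)|\alpha|^2.
\]
Lemma~\ref{lem:volume}, with $w=\sqrt2\,|\varphi^+|$, gives
\[
 9\Vol_g(M)\le2\int_M|\varphi^+|^2\,dv_g=8\pi^2c_+^2,
\]
which is \eqref{eq:forms}.

Suppose that equality holds. Since $c^2>0$, we have $b_2(M)>0$, so
$\alpha$ is parallel by Lemma~\ref{lem:volume}. The real symmetric
tensor
\[
 q(X,Y)=\re\langle\alpha(X),\alpha(Y)\rangle
\]
is then parallel as well. If $\alpha=\xi+\ii\eta$ in a unitary frame
of $L$, then $q=\xi\otimes\xi+\eta\otimes\eta$, so $q$ has rank one or
two. By the de Rham decomposition theorem, the universal cover of $M$
is a Riemannian product with a factor of that dimension. The universal
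cover is compact, which excludes a factor of dimension one. Both
factors are therefore closed simply connected surfaces.
\end{proof}

When $b^-\ge1$, the hypothesis of Proposition~\ref{pro:forms} forces
$c_+^2\ge c^2\ge3$, and \eqref{eq:forms} does not improve Bishop's
bound. This is the reason for the restriction to definite manifolds.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
If $M$ is not simply connected, then $\Vol_g(M)\le\omega_4/2$ by
\eqref{eq:bishop}, and both inequalities hold strictly. We therefore
assume that $M$ is simply connected, and orient it so that $b^-=0$.
Donaldson's theorem \cite{D83} states that a positive definite
intersection form of a smooth closed simply connected four-manifold is
diagonalizable over the integers. Thus $H^2(M;\mathbb Z)$ has a basis
$x_1,\dots,x_{b_2}$ with
\[
 x_i\cdot x_j=\delta_{ij}.
\]

Suppose first that $b_2\ge2$, and take $c=x_1+x_2$. Then
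\[
 c_+^2=c^2=2>1+b^-,
\]
so Proposition~\ref{pro:forms} gives $\Vol_g(M)\le\frac23\omega_4$.
Equality would make $M$ diffeomorphic to
$\mathbb S^2\times\mathbb S^2$, whose intersection form is indefinite.
This proves \eqref{eq:main-two}, and also \eqref{eq:main-one} with
strict inequality.

Now suppose that $b_2=1$. Here we use the $\mathrm{spin}^c$ structure
chosen in \cite{GL98}; see \cite[Appendix~D]{LM89} for the standard
facts about such structures. The Euler characteristic and signature of
$M$ are $\chi=3$ and $\tau=1$. The class $c=3x_1$ satisfies
$c\cdot x\equiv x\cdot x\pmod2$ for all $x\in H^2(M;\mathbb Z)$, so it
reduces to $w_2(M)$. Hence it is the Chern class of the determinant
line bundle $L$ of a $\mathrm{spin}^c$ structure. Give $L$ the
connection \eqref{eq:connection}. The associated Dirac operator has
index
\[
 \frac{c^2-\tau}{8}=1,
\]
so it has a nontrivial solution $\psi$ of positive chirality. The
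Lichnerowicz formula reads
\[
 \Delta\psi=\frac{R_g}{4}\,\psi+\frac12F^+\cdot\psi.
\]
By \eqref{eq:normal-form}, Clifford multiplication by $F^+$ has norm
at most $\sqrt2\,|\varphi^+|$. With $w=|\varphi^+|/\sqrt2$, it follows
that
\begin{equation}\label{eq:spinor}
 \re\langle\Delta\psi,\psi\rangle
 \ge\Bigl(\frac{R_g}{4}-w\Bigr)|\psi|^2
 \ge(3-w)|\psi|^2.
\end{equation}
Clifford multiplication by one-forms satisfies \eqref{eq:symbol}, so
Lemma~\ref{lem:volume} applies and gives
\[
 9\Vol_g(M)\le\frac12\int_M|\varphi^+|^2\,dv_g
 =2\pi^2c^2=18\pi^2.
\]
This is \eqref{eq:main-one}.

Finally, assume that $\Vol_g(M)=2\pi^2$. By Lemma~\ref{lem:volume},
$w\equiv3$ and $\psi$ is parallel, hence nowhere zero. Then
\eqref{eq:spinor} gives $R_g\equiv12$, which together with
$\Ric_g\ge3g$ implies $\Ric_g=3g$. For an Einstein metric, the
Gauss--Bonnet and signature formulas combine to give
\[
 2\chi-3\tau
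 =\frac1{4\pi^2}\int_M
 \Bigl(2|W^-|^2+\frac{R_g^2}{24}\Bigr)dv_g,
\]
where $W^-$ is the anti-self-dual Weyl curvature. The left-hand side
is $3$, and the scalar curvature term on the right contributes
$6\cdot2\pi^2/(4\pi^2)=3$. Therefore $W^-=0$. By Hitchin's theorem
\cite[Theorem~13.30]{B87}, a closed oriented half conformally flat
Einstein four-manifold of positive scalar curvature is, up to scale,
the round sphere or the Fubini--Study projective plane. Since $b_2=1$,
the manifold $(M,g)$ is isometric to $(\CP^2,\gfs)$. Conversely,
$\gfs$ has volume $\frac34\omega_4$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:sphere}]
If $\Vol_g(M)\ge\frac23\omega_4$, then $M$ is simply connected by
\eqref{eq:bishop}, and $b_2\le1$ by \eqref{eq:main-two}. According to
Freedman \cite{F82}, a smooth closed simply connected four-manifold is
homeomorphic to $\mathbb S^4$ if $b_2=0$, and to $\CP^2$ if $b_2=1$.
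This proves the first assertion. If moreover
$\Vol_g(M)\ge\frac34\omega_4$ and $b_2=1$, then equality holds in
\eqref{eq:main-one}, and the second assertion follows.
\end{proof}

\end{document}
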